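\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\Lm}{\Lambda}
\newcommand{\mN}{\mathcal N}
\newcommand{\mO}{\mathcal O}
\newcommand{\mG}{\mathcal G}
\newcommand{\mS}{\mathcal S}
\newcommand{\mF}{\mathcal F}
\DeclareMathOperator{\sinc}{sinc}

\title{Controllability of quasi-linear Hamiltonian NLS equations\\ from arbitrary open sets}
\author{Claude}
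\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent\textbf{Abstract.}
On flat tori of every dimension, and on closed surfaces of negative curvature, we show that any quasi-linear Hamiltonian Schr\"odinger equation can be steered exactly between two small states, in any time, by a force supported in any nonempty open set. No geometric control condition is assumed. Smooth data give smooth controls; Sobolev data lose an arbitrarily small amount of regularity, at a single instant. This holds although the linearized equation may be uncontrollable at solutions arbitrarily close to zero. The result follows from a criterion, valid on every closed manifold, which involves only the small-time cost of the free equation.
\emph{MSC2020:} 35Q55, 93B05, 93B07.
\end{small}

\bigskip

\noindent\emph{Contents.}
\ref{sec:intro} Introduction ---
\ref{sec:trap} Trapping for the linearized operator ---
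\ref{sec:obs} Observability ---
\ref{sec:con} Controllability ---
\ref{sec:proofs} Proofs ---
\ref{sec:tame} Appendix A. Tame estimates ---
\ref{sec:WP} Appendix B. Well-posedness of the forced equation.

\section{Introduction}\label{sec:intro}

Let $M$ be a closed connected smooth Riemannian manifold of dimension $d\ge1$, with Laplacian $\Delta$. This paper concerns the controlled nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\pa_t u+\ii\Delta u=\ii\mN(u)+f,\qquad x\in M,
\end{equation}
where $\mN$ is a general quasi-linear Hamiltonian nonlinearity. To describe it, fix smooth real vector fields $Z_1,\dots,Z_n$ spanning the tangent space at each point (on a torus, $Z_j=\pa_{x_j}$), and put $Du:=(u,Z_1u,\dots,Z_nu)$. We identify $\C$ with $\R^2$, and take gradients and adjoints with respect to $(u,v):=\mathrm{Re}\int_Mu\bar v$. Then
\begin{equation}\label{N}
\mN(u):=D^*\big[(\nabla_yG)(x,Du)\big],
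\end{equation}
where
\begin{equation}\label{G}
G\in C^\infty(M\times\C^{n+1},\R),\qquad |G(x,y)|\le C|y|^3\quad\text{for }|y|\le1 .
\end{equation}
Thus \eqref{NLS} reads $\pa_tu=\ii\nabla H(u)+f$, with
\[
H(u)=\int_M\Big(\tfrac12|\nabla u|^2+G(x,Du)\Big)\,dx .
\]
On the circle this is the class studied by Baldi, Haus and Montalto \cite{BHM}, with a smooth density $G$. A model case is $G=\frac14|\nabla|u|^2|^2$, which gives the superfluid film equation
\begin{equation}\label{film}
\pa_tu+\ii\Delta u+\ii u\,\Delta|u|^2=f .
\end{equation}

We write $H^s:=H^s(M,\C)$, with norm $\|\cdot\|_s$, and $\|u\|_{T,s}:=\sup_{t\in[0,T]}\|u(t)\|_s$. Our main theorem puts no geometric restriction on the control region.

\begin{theorem}[Controllability]\label{thm:1}
Let $M$ be a flat torus $\R^d/\Gamma$, with any $d\ge1$ and any lattice $\Gamma$, or a closed surface of negative curvature. Let $\om\subset M$ be any nonempty open set, let $T>0$ and $s_1>s_0>\frac d2+3$, and let $G$ satisfy \eqref{G}. There is $\delta_*>0$ such that, whenever
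\[
\|u_{in}\|_{s_1}+\|u_{end}\|_{s_1}\le\delta_*,
\]
one can find $f\in C([0,T],H^{s_0})$, supported in $[0,T]\times\om$, for which \eqref{NLS} has exactly one solution $u\in C([0,T],H^{s_0})$ with $u(0)=u_{in}$, and this solution satisfies
\[
u(T)=u_{end}.
\]
The same pair $(u,f)$ has the following regularity.

$(i)$ If $u_{in},u_{end}\in H^s$ for some $s\ge s_1$, then $u,f$ are continuous from $[0,T]\setminus\{T/2\}$ to $H^s$. For every $r<s$ they belong to $C([0,T],H^r)$, and
\begin{equation}\label{est}
\|u\|_{T,r}+\|f\|_{T,r}\le C_{r,s}\big(\|u_{in}\|_s+\|u_{end}\|_s\big).
\end{equation}

$(ii)$ If $u_{in},u_{end}\in C^\infty(M)$, then $u,f\in C^\infty([0,T]\times M)$.
\end{theorem}

\begin{remark}
The theorem gives local exact controllability, with no loss, in $C^\infty(M)$ and in each of the spaces $\bigcap_{r<s}H^r$, $s>s_1$. For data in $H^s$ it does not give $r=s$ in \eqref{est}. That endpoint is reached under the geometric control condition in \cite{BHM,IN}; we do not know whether it holds without that condition. Large data are not considered here.
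\end{remark}

Theorem \ref{thm:1} comes from a criterion that refers only to the free group $U(t):=e^{-\ii t\Delta}$. Given an open set $\om_0\subset M$ and $\tau>0$, let $K(\tau)\in[3,\infty]$ be the smallest number $K\ge3$ such that
\begin{equation}\label{obs}
\|v\|_0^2\le K\int_0^\tau\|U(t)v\|_{L^2(\om_0)}^2\,dt\qquad\forall v\in L^2(M).
\end{equation}

\begin{theorem}[Linear criterion]\label{thm:2}
Let $M$ be any closed connected manifold, and let $\om_0,\om$ be open sets with $\overline{\om_0}\subset\om$. If
\begin{equation}\label{LL}
\int_0^1\log\log K(\tau)\,d\tau<\infty,
\end{equation}
then the conclusions of Theorem \ref{thm:1} hold on $M$, for all $T>0$, all $s_1>s_0>\frac d2+3$ and all $G$ satisfying \eqref{G}.
\end{theorem}

The geometric control condition (GCC) asks that every geodesic meet $\om$. It implies $K(\tau)\le Ce^{C/\tau}$ for a suitable $\om_0$, see \cite{Miller}. So Theorem \ref{thm:2} also covers every closed manifold under GCC.

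The last theorem shows that Theorem \ref{thm:1} cannot be obtained by controlling the linearized equation at all small states.

\begin{theorem}[The linearized equation is not controllable]\label{thm:3}
Let $M=\T^2:=(\R/2\pi\Z)^2$, and let $\om$ be an open set whose closure does not meet $\{\sin x_2=0\}$. Equation \eqref{film}, with $f=0$, has smooth solutions $u_\e=e^{\ii\mu_\e t}\phi_\e(x_2)$, $\e>0$, such that $\phi_\e\to0$ in $C^\infty$ as $\e\to0$, with the following property. For each $\e$ there is $h_{in}\in C^\infty(\T^2)$ which the equation linearized at $u_\e$ cannot bring to zero, in any time $T>0$, by any control in $L^2((0,T)\times\om)$.
\end{theorem}

\subsection{Some related literature}

Lebeau \cite{Lebeau} proved that GCC is sufficient for the control of the linear Schr\"odinger equation. It is not necessary. Every nonempty open set is a control region on tori, by Haraux \cite{Haraux}, Jaffard \cite{Jaffard} and Komornik \cite{Komornik}; see \cite{AM,BZhu} for potentials and rough settings. The same holds on negatively curved surfaces, by Jin \cite{Jin} and Dyatlov, Jin and Nonnenmacher \cite{DJN}. For semilinear equations such results transfer to small data by a fixed point argument, as in Rosier and Zhang \cite{RZ}. For large data and long times we refer to \cite{DGL,Laurent}.

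In the quasi-linear case, internal controllability was first obtained in one space dimension, where GCC is automatic: for water waves by Alazard, Baldi and Han-Kwan \cite{ABH}, for perturbations of KdV by Baldi, Floridia and Haus \cite{BFH} (with a loss like that in \eqref{est}, removed in \cite{BH}), and for NLS in \cite{BHM}. In higher dimension Zhu \cite{Zhu} treated water waves under GCC.

The work closest to ours is by Iandoli and Niu \cite{IN}. They control small data in $H^s(\T^d)$, $s>\frac d2+2$, for the nonlinearities $g_1'(|u|^2)\Delta(g_1(|u|^2))u+g_2(|u|^2)u$ with polynomials $g_1,g_2$, again under GCC. Theorem \ref{thm:1} removes that condition, allows every smooth Hamiltonian density, and applies to curved surfaces. We know of no earlier controllability result for a quasi-linear Schr\"odinger equation without GCC.

\subsection{Strategy of the proof}

The proofs in \cite{BHM,IN} solve a control problem for the equation linearized (or paralinearized) at an arbitrary small state, and then run a Nash-Moser or a Kato scheme. Such a state perturbs the metric. GCC survives small perturbations, but observability without GCC does not: a stable closed geodesic may appear outside $\om$. This is the mechanism behind Theorem \ref{thm:3}.

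We use the linearization at zero and no other. On a time interval of length $\tau$ we apply to the \emph{nonlinear} equation the control that would bring the \emph{free} equation to rest. The state that remains is quadratically small in $L^2$, in terms of higher norms of the initial one. Meanwhile the high norms are multiplied only by a power of $K(\tau/2)$, thanks to tame estimates for the Cauchy problem. By interpolation, an intermediate norm $z$ of the state obeys
\[
z_{j+1}\le C K(\tau_j/2)^{C}\,z_j^{\kappa},\qquad \kappa>1,
\]
when the step is repeated on consecutive intervals of lengths $\tau_j$. Condition \eqref{LL} allows us to take $\sum\tau_j=T/2$ and still have $z_j\to0$. Informally, each step lowers the amplitude of the solution, and this releases a new range of frequencies from the trap that the solution itself creates. On each interval the control is a linear function of the state at the left endpoint, and this function does not depend on $G$.

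Iterations on shrinking time intervals go back to Lebeau and Robbiano \cite{LR}. They have been used for nonlinear parabolic problems by Liu, Takahashi and Tucsnak \cite{LTT} and, in a form close to ours, by Alabau-Boussouira, Cannarsa and Urbani \cite{ACU}. The observation made here is that the iteration also absorbs a loss of derivatives, in an equation with no dissipation and no smoothing.

The two other ingredients are variants of known results, which we prove in the form we need. The first is the bound $K(\tau)\le\exp(C\tau^{-A})$ of Section \ref{sec:obs}. On tori, quantitative observability was studied by Tenenbaum and Tucsnak \cite{TT} and recently by Le Balc'h and Yu \cite{LY}. Our proof combines Haraux's device for removing frequencies \cite{Haraux} with the familiar splitting of the discrete paraboloid into pieces of lower dimension (see \cite{BZhu}). On surfaces we start from \cite{DJN} and use the resolvent method of Burq and Zworski \cite{BZ}. The second ingredient is well-posedness. On tori, without forcing, it is due to Feola and Iandoli \cite{FI}, and to Iandoli \cite{Ian} for $s>\frac d2+3$. Appendix B gives a proof on any manifold, by the classical device of using time derivatives as energies, together with the Bona-Smith argument \cite{BS}.

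\subsection{Functional setting and the Cauchy problem}

Let $\Lm:=(1-\Delta)^{1/2}$ and $\|u\|_s:=\|\Lm^su\|_{L^2}$, so that $\|u\|_r\le\|u\|_0^{1-r/s}\|u\|_s^{r/s}$ for $0\le r\le s$. The notation $a\lesssim b$ means $a\le Cb$. Constants may depend on $M,G,T,\om,\om_0$ and on the Sobolev indices involved, but never on the length $\tau$ of a subinterval. We put $\sinc y:=(\sin y)/y$, and note that $|\sinc y|\le1-c\min(1,y^2)$.

The following statement is proved in Appendix B.

\begin{proposition}\label{prop:WP}
Let $T>0$ and $s_0>\frac d2+3$. There is $\delta_0>0$ such that, if $\tau\in(0,T]$, $f\in C([0,\tau],H^{s_0})$ and $\|v\|_{s_0}+\|f\|_{\tau,s_0}\le\delta_0$, then \eqref{NLS} has exactly one solution $u\in C([0,\tau],H^{s_0})$ with $u(0)=v$. It satisfies $\|u\|_{\tau,s_0}\le1$. For every $s>1$ such that $v\in H^s$ and $f\in C([0,\tau],H^s)$, one has $u\in C([0,\tau],H^s)$ and
\begin{equation}\label{tame}
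\|u\|_{\tau,s}\le C_s\big(\|v\|_s+\|f\|_{\tau,s}\big).
\end{equation}
\end{proposition}

By \eqref{G}, for bounded $y$ we have $|\nabla_yG|+|\nabla_x\nabla_yG|\lesssim|y|^2$ and $|\nabla^2_yG|\lesssim|y|$. Hence
\begin{equation}\label{quad}
\|\mN(u)\|_0\lesssim\|Du\|_{L^\infty}\|Du\|_1\lesssim\|u\|_{s_0-2}\|u\|_2\qquad\text{if }\|u\|_{s_0}\le1 .
\end{equation}

\section{Trapping for the linearized operator}\label{sec:trap}

This section concerns \eqref{film} on $\T^2$, and is needed only for Theorem \ref{thm:3}.

\begin{lemma}\label{lem:wave}
For each $\e>0$, equation \eqref{film} with $f=0$ has a smooth solution $e^{\ii\mu t}\phi(x_2)$, where $\phi$ is real and vanishes exactly at $x_2=0$ and $x_2=\pi$. Moreover $\phi\to0$ in $C^\infty$ as $\e\to0$.
\end{lemma}

\begin{proof}
Let $y\mapsto\psi(y)$ be the inverse of the map $\psi\mapsto\mu^{-1/2}\int_0^\psi(1+2\e^2\sin^2\sigma)^{1/2}d\sigma$, where $\mu>0$ is chosen so that $\psi(y+\pi)=\psi(y)+\pi$. Put $\phi:=\e\sin\psi$. Then $(1+2\phi^2)\phi'^2=\mu(\e^2-\phi^2)$. Differentiating, and dividing by $\phi'$, whose zeros are isolated, we get $\mu\phi=-\phi''-\phi(\phi^2)''$. This is the required equation. The last claim holds because $\psi$ is smooth in $(\e,y)$ up to $\e=0$.
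\end{proof}

Fix $\e$. Writing the perturbation as $e^{\ii\mu t}h$, the linearized equation becomes
\begin{equation}\label{lin}
\pa_th=\ii\mathcal Ah+e^{-\ii\mu t}f,\qquad \mathcal Ah:=A_+\,\mathrm{Re}\,h+\ii A_-\,\mathrm{Im}\,h,
\end{equation}
where $A_-:=-\Delta-\mu-(\phi^2)''$ and $A_+h:=A_-h-2\phi\Delta(\phi h)$. The operator $\mathcal A$ is symmetric.

\begin{lemma}\label{lem:modes}
Let $\om$ be as in Theorem \ref{thm:3}. For every large integer $k$ there is a smooth solution $g_k$ of $\pa_tg=\ii\mathcal Ag$ with $g_k(0)=P_k(x_2)\cos kx_1$, such that $\|P_k\|_0=1$, $\|P_k\|_s\le C_sk^s$ for all $s\ge0$, and
\[
\sup_{t\in\R}\|g_k(t)\|_{L^2(\om)}=O(k^{-\infty}).
\]
\end{lemma}

\begin{proof}
On the functions $P(x_2)\cos kx_1$, the operators $A_\pm$ act as self-adjoint operators on the circle, which we denote in the same way. They satisfy $A_+\ge A_-\ge k^2-C$. For large $k$ let
\[
\nu^2:=\min_{P\ne0}\frac{(A_+P,P)}{(A_-^{-1}P,P)}\ \ge\ (k^2-C)^2,\qquad\nu>0 .
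\]
By compactness there is a real normalized minimizer $P_k$, and it solves $A_-A_+P_k=\nu^2P_k$.

Take a normalized test function $P$ supported in $|x_2|\le k^{-1/2}$, with $\|P'\|_0^2\lesssim k$. Since $\phi(0)=0$, we have $(A_\pm P,P)\le k^2+Ck$. Also $(A_-^{-1}P,P)\ge(A_-P,P)^{-1}$. Hence $\nu^2=k^4(1+O(k^{-1}))$.

It follows that $k^{-4}(A_-A_+-\nu^2)$ is a semiclassical differential operator, with parameter $1/k$ and principal symbol $(1+2\phi^2)(1+\xi^2)^2-1$. It is elliptic outside the set $\{\phi=0,\ \xi=0\}$. The elliptic estimate (see \cite[Appendix E]{DZ}) gives $\|P_k\|_s\le C_sk^s$, and shows that $P_k$ and its derivatives are $O(k^{-\infty})$ on compact subsets of $\{\phi\neq0\}$. The function
\[
g_k:=\big(\cos(\nu t)P_k+\ii\nu^{-1}\sin(\nu t)A_+P_k\big)\cos kx_1
\]
has all the required properties.
\end{proof}

\section{Observability}\label{sec:obs}

We prove that $K(\tau)\le\exp(C\tau^{-A})$ for small $\tau$, for every nonempty open set $\om_0$, on the manifolds of Theorem \ref{thm:1}.

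\subsection{Flat tori}

Let $\Gamma^*:=\{k\in\R^d:k\cdot\Gamma\subset2\pi\Z\}$ and $\sigma_k:=(|k|^2,k)\in\R^{1+d}$. By density it suffices to consider the finite sums
\begin{equation}\label{sum}
u(z)=\sum_{k\in\Gamma^*}c_ke^{\ii\sigma_k\cdot z},\qquad z=(t,x).
\end{equation}
Let $Q_\e:=[-\e,\e]^{1+d}$ and $\e\in(0,\frac12]$. We call a function of $\e$ \emph{moderate} if it is bounded by $\exp(\e^{-A})$ for some $A$ depending only on $\Gamma$. This property is preserved by sums, by products, and by the substitution $\e\mapsto\e/3$.

Fix a Gevrey function $\varphi\ge0$, supported in $Q_1$, with $\int\varphi=1$ and $|\hat\varphi(\zeta)|\lesssim e^{-|\zeta|^{1/2}}$. Define
\[
\mS_ku(z):=\int\varphi(z')e^{-\ii\e\sigma_k\cdot z'}u(z+\e z')\,dz'=\sum_lc_l\,\hat\varphi\big(\e(\sigma_k-\sigma_l)\big)e^{\ii\sigma_l\cdot z}.
\]
This operator leaves the coefficient $c_k$ unchanged, and $\sup_{Q_a}|\mS_ku|\le\sup_{Q_{a+\e}}|u|$ for $a\ge0$. The points $\sigma_l$ are uniformly separated, so for all $k$ and all $R\ge0$
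\begin{equation}\label{tail}
\sum_{l:\,|\sigma_l-\sigma_k|\ge R}\big|\hat\varphi\big(\e(\sigma_k-\sigma_l)\big)\big|\lesssim\e^{-d-1}e^{-\sqrt{\e R}/2}.
\end{equation}

\begin{lemma}\label{lem:coef}
There is a moderate $C(\e)$ such that $\max_k|c_k|\le C(\e)\sup_{Q_\e}|u|$ for all sums \eqref{sum}.
\end{lemma}

\begin{proof}
We prove by induction on $r=0,\dots,d$ that the inequality holds, with a moderate constant $C_r$ independent of $V$, when the frequencies $k$ of $u$ lie in an affine subspace $V\subset\R^d$ of dimension at most $r$. The case $r=0$ is trivial. Let $\dim V=r\ge1$. Choose $R=\e^{-B}\ge1$, with $B$ so large that the sum in \eqref{tail} is at most $1/(2C_{r-1})$ for all $\e\le\frac12$.

\emph{Step 1: low and high frequencies.} Let $k_V$ be the point of $V$ closest to the origin. Given $k\in V\cap\Gamma^*$, call $l\in V\cap\Gamma^*$ a \emph{neighbour} of $k$ if $|\sigma_l-\sigma_k|<R$. For a neighbour, $m:=l-k$ satisfies $|m|\le R$ and $|2k\cdot m+|m|^2|\le R$. Since $k_V\cdot m=0$, we get $|(k-k_V)\cdot m|\le R^2$.

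Suppose that $r$ of these vectors, $m_1,\dots,m_r$, are linearly independent. Then $|m_1\wedge\dots\wedge m_r|\ge c>0$, because the wedge product is a nonzero element of a fixed lattice. The dual basis of $m_1,\dots,m_r$ in their span therefore has norms $\lesssim R^{r-1}$. Hence $|k-k_V|\le C_0R^{r+1}$, with $C_0\geq1$ depending only on $\Gamma$.

Call $k$ \emph{low} if this last inequality holds, and \emph{high} otherwise. The number $J$ of low frequencies is $\lesssim R^{d(r+1)}$. The neighbours of a high frequency lie in an affine subspace of dimension at most $r-1$.

\emph{Step 2: sums with high frequencies only.} Choose $k$ with $|c_k|$ maximal. Write $\mS_ku=u'+u''$, where $u'$ collects the neighbours of $k$, including $k$ itself. By the choice of $R$, $|u''|\le|c_k|/(2C_{r-1})$ everywhere. The inductive hypothesis applies to $u'$, and gives $|c_k|\le C_{r-1}\sup_{Q_{2\e}}|u|+\frac12|c_k|$. Thus
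\begin{equation}\label{high}
\max_k|c_k|\le2C_{r-1}\sup_{Q_{2\e}}|u| .
\end{equation}

\emph{Step 3: general sums.} We may assume $J\ge1$. Let $\eta:=\e/J$. For each low frequency $b$ put
\[
\mF_bu(t,x):=u(t,x)-(2\eta)^{-d}\int_{[-\eta,\eta]^d}e^{-\ii b\cdot y}u(t,x+y)\,dy .
\]
This operator multiplies $c_l$ by $1-\prod_j\sinc(\eta(l-b)_j)$. The multiplier vanishes for $l=b$, and otherwise lies in $[c\eta^2,2]$, with a fixed $c\le1$. A product of at most $J$ such operators increases the supremum by a factor at most $2^J$, at the price of enlarging the cube by $\e$. Both $2^J$ and $W:=(c\eta^2)^{-J}$ are moderate, because $J$ is bounded by a power of $1/\e$.

The sum $(\prod_b\mF_b)u$ has only high frequencies. So \eqref{high} gives
\[
\max_{l\ \mathrm{high}}|c_l|\le 2C_{r-1}2^JW\sup_{Q_{3\e}}|u| .
\]
If $b$ is low, we evaluate $(\prod_{b'\ne b}\mF_{b'})\mS_bu$ at $z=0$. The only low frequency left in this sum is $b$. By \eqref{tail} with $R=0$,
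\[
W^{-1}|c_b|\lesssim2^J\sup_{Q_{2\e}}|u|+2^J\e^{-d-1}\max_{l\ \mathrm{high}}|c_l| .
\]
All the constants are moderate. Replacing $\e$ by $\e/3$ completes the induction.
\end{proof}

\begin{lemma}[Observability on tori]\label{lem:tori}
If $M$ is a flat torus and $\om_0\neq\emptyset$, then $K(\tau)\le\exp(C\tau^{-A})$ for small $\tau$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:coef} to $\mS_ku$. There is $z_k\in Q_\e$ such that
\[
|c_k|\le C(\e)|\mS_ku(z_k)|=C(\e)\Big|\int u\,\bar\psi_k\Big|,\qquad
\psi_k(z):=\e^{-1-d}\varphi\Big(\frac{z-z_k}\e\Big)e^{\ii\sigma_k\cdot z}.
\]
The functions $\psi_k$ are supported in $Q_{2\e}$. Integrating by parts,
\[
\Big|\int\psi_k\bar\psi_l\Big|\lesssim\e^{-1-d}\big(1+\e|\sigma_k-\sigma_l|\big)^{-d-2}.
\]
By Schur's test, their Gram matrix has norm $\lesssim\e^{-2-2d}$. Therefore
\[
\sum_k|c_k|^2\lesssim C(\e)^2\e^{-2-2d}\int_{Q_{2\e}}|u|^2 .
\]
A translation in $z$ changes only the phases of the $c_k$. For $\e=c\tau$, with $c$ small, a translate of $Q_{2\e}$ embeds in $(0,\tau)\times\om_0$. This proves the lemma.
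\end{proof}

\subsection{Surfaces of negative curvature}

We use two published estimates. The first is the spectral inequality \cite{LR,JL}. On any closed connected manifold, if $\om_0\ne\emptyset$ and $v$ is a sum of eigenfunctions of $-\Delta$ with eigenvalues at most $E$, then
\begin{equation}\label{spec}
\|v\|_0\le Ce^{C\sqrt E}\|v\|_{L^2(\om_0)} .
\end{equation}
The second is Theorem 2 of \cite{DJN}, applied to a nonzero symbol $a(x)$ supported in $\om_0$. On a closed surface of negative curvature, for all small $h$ and all $v\in H^2$,
\[
\|v\|_0\le C\|v\|_{L^2(\om_0)}+Ch^{-1}\log(1/h)\,\|(h^2\Delta+1)v\|_0 .
\]
With $E=h^{-2}$, it implies the following hypothesis for $\gamma=1/4$.

\begin{lemma}[Observability from a resolvent estimate]\label{lem:res}
Let $M$ be closed and connected. Suppose that, for some $\gamma\in(0,1]$ and all large $E$,
\begin{equation}\label{res}
\|v\|_0\lesssim\|v\|_{L^2(\om_0)}+E^{-\gamma}\|(\Delta+E)v\|_0\qquad\forall v\in H^2 .
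\end{equation}
Then $K(\tau)\le\exp(C\tau^{-A})$ for small $\tau$.
\end{lemma}

\begin{proof}
Let $\tau\le1$ and $E_0:=(C_1/\tau)^{1/\gamma}$, with $C_1$ large. We may take $v$ to be a finite sum of eigenfunctions.

Suppose first that all its eigenvalues exceed $E_0$. Fix a nonzero $\theta\in C_c^\infty(0,1)$, and put $w:=\theta(t/\tau)U(t)v$ and $g:=\tau^{-1}\theta'(t/\tau)U(t)v$. Their Fourier transforms in time satisfy $\ii(E+\Delta)\hat w(E)=\hat g(E)$. Using \eqref{res} for $E\ge E_0/2$, and the spectral theorem for $E<E_0/2$, we obtain
\[
\|\hat w(E)\|_0\lesssim\|\hat w(E)\|_{L^2(\om_0)}+E_0^{-\gamma}\|\hat g(E)\|_0\qquad\forall E\in\R .
\]
We square and apply Plancherel's theorem. The last term contributes $\lesssim C_1^{-2}\tau\|v\|_0^2$, which is absorbed if $C_1$ is large. So
\begin{equation}\label{hf}
\tau\|v\|_0^2\lesssim\int_0^\tau\|U(t)v\|^2_{L^2(\om_0)}\,dt .
\end{equation}

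Now let $v$ be arbitrary. Write $v=v^\flat+v^\sharp$, where $v^\sharp$ collects the eigenvalues larger than $E_0+1$. Let $e_1,\dots,e_J$ be the distinct eigenvalues in $[0,E_0]$. By Weyl's law $J\lesssim E_0^{d/2}$. Put $\eta:=\tau/J$, and apply to $U(t)v$ the $J$ operators
\[
u(t)\mapsto u(t)-\frac1{2\eta}\int_{-\eta}^\eta e^{-\ii e_jt'}u(t+t')\,dt' .
\]
The result is $U(t)m(-\Delta)v$, where $m(E):=\prod_j(1-\sinc(\eta(E-e_j)))$. The function $m$ vanishes at each $e_j$, and is at least $(c\eta^2)^J$ for $E\ge E_0+1$. Applying \eqref{hf} to $m(-\Delta)v$, we find
\[
\tau\|v^\sharp\|_0^2\lesssim4^J(c\eta^2)^{-2J}\int_{-\tau}^{2\tau}\|U(t)v\|^2_{L^2(\om_0)}\,dt .
\]
Finally, \eqref{spec} applied to $U(t)v^\flat$ gives, for every $t$,
\[
\|v^\flat\|_0\le Ce^{C\sqrt{E_0+1}}\big(\|U(t)v\|_{L^2(\om_0)}+\|v^\sharp\|_0\big).
\]
We square this, average over $t\in(0,\tau)$, and translate the time interval. Since $J$ and $E_0$ are bounded by powers of $C/\tau$, we get $K(3\tau)\le\exp(C\tau^{-A})$.
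\end{proof}

\section{Controllability}\label{sec:con}

In this section $M,\om_0,\om,T,s_0,s_1$ are as in Theorem \ref{thm:2}. The function $K$ is nonincreasing, so by \eqref{LL} it is finite everywhere. Fix $\chi\in C_c^\infty(\om)$ and $\theta\in C_c^\infty(0,1)$, with values in $[0,1]$, such that $\chi=1$ on $\om_0$ and $\theta=1$ on $[\frac14,\frac34]$.

We start with the Hilbert uniqueness method for the free equation. The commutator argument for the regularity of the control follows Dehman and Lebeau \cite{DL}; we keep track of the constants.

\begin{lemma}[Control of the free equation]\label{lem:HUM}
Let $\tau\in(0,T]$ and $K:=K(\tau/2)$. There is a linear map $v\mapsto f=\mathcal C_\tau v$, defined on $L^2$, such that $f$ has compact support in $(0,\tau)\times\om$,
\begin{equation}\label{null}
U(\tau)v+\int_0^\tau U(\tau-t)f(t)\,dt=0,
\end{equation}
and, for all real $r\ge0$ and all integers $l\ge0$,
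\begin{equation}\label{cost}
\|\pa_t^lf\|_{\tau,r}\le C_{r,l}\,K^{r+3l+1}\|v\|_{r+2l} .
\end{equation}
If $v\in H^{r+2l}$, then $f\in C^l([0,\tau],H^r)$.
\end{lemma}

\begin{proof}
Let $\mG:=\int_0^\tau\theta(t/\tau)U(-t)\chi U(t)\,dt$. By \eqref{obs}, $(\mG w,w)\ge K^{-1}\|w\|_0^2$. So $\mG$ is invertible on $L^2$, with $\|\mG^{-1}\|\le K$. The control
\[
f(t):=-\theta(t/\tau)\,\chi\,U(t)\mG^{-1}v
\]
satisfies \eqref{null}.

Let $r\ge1$ be an integer. The commutator $[\Lm^r,\chi]$ has order $r-1$, and $\Lm$ commutes with $U(t)$. Hence $[\Lm^r,\mG]$ is bounded from $H^{r-1}$ to $L^2$ and from $H^r$ to $H^1$, uniformly in $\tau$. In particular $\Lm^r\mG\Lm^{-r}-\mG$ is compact on $L^2$. Thus $\mG$ is Fredholm of index zero on $H^r$. Being injective, it is invertible there. Moreover
\[
\|w\|_r\le K\|\mG\Lm^rw\|_0\le K\big(\|\mG w\|_r+C_r\|w\|_{r-1}\big).
\]
By induction and interpolation, $\|\mG^{-1}v\|_r\le C_rK^{r+1}\|v\|_r$ for all real $r\ge0$. Each time derivative of $f$ costs either two space derivatives or a factor $\tau^{-1}$. Since \eqref{obs} forces $\tau^{-1}\le K$, estimate \eqref{cost} follows.
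\end{proof}

Define
\[
\beta:=1-\frac{s_0}{s_1}\in(0,1),\qquad\kappa:=1+\beta,\qquad[v]:=\|v\|_0^\beta\,\|v\|_{s_1}^{1-\beta}.
\]
By interpolation,
\begin{equation}\label{interp}
\|v\|_{s_0}\le[v]\le\|v\|_{s_1},\qquad\|v\|_{s_0-2}\|v\|_2\le[v]\,\|v\|_0 .
\end{equation}

\begin{lemma}[One nonlinear step]\label{lem:step}
There is $C_*\ge1$ with the following property. Let $\tau\in(0,T]$, $K:=K(\tau/2)$ and $\Theta:=C_*K^{s_1+2}$. Let $v\in H^{s_1}$ satisfy $\Theta[v]\le1$. Then \eqref{NLS}, with $f=\mathcal C_\tau v$ and $u(0)=v$, has a solution on $[0,\tau]$. For every $s>1$ such that $v\in H^s$, the solution lies in $C([0,\tau],H^s)$, and
\begin{equation}\label{step1}
\|u\|_{\tau,s}+\|f\|_{\tau,s}\le C_sK^{s+1}\|v\|_s .
\end{equation}
Furthermore
\begin{equation}\label{step2}
\|u(\tau)\|_0\le\Theta[v]\,\|v\|_0,\qquad[u(\tau)]\le\Theta[v]^\kappa .
\end{equation}
\end{lemma}

\begin{proof}
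By \eqref{cost} and \eqref{interp}, $\|v\|_{s_0}+\|f\|_{\tau,s_0}\lesssim K^{s_0+1}[v]\le1/C_*$. So Proposition \ref{prop:WP} applies if $C_*$ is large, and \eqref{step1} follows from \eqref{tame} and \eqref{cost}.

By Duhamel's formula and \eqref{null},
\[
u(\tau)=\ii\int_0^\tau U(\tau-t)\mN(u(t))\,dt .
\]
We use \eqref{quad}, then \eqref{step1} with $s=s_0-2$ and $s=2$, and then \eqref{interp}. This gives
\[
\|u(\tau)\|_0\lesssim K^{s_0+2}\|v\|_{s_0-2}\|v\|_2\le K^{s_0+2}[v]\,\|v\|_0 .
\]
For large $C_*$ we obtain the first bound in \eqref{step2}, and also $\|u(\tau)\|_{s_1}\le\Theta\|v\|_{s_1}$, by \eqref{step1}. Raising these two inequalities to the powers $\beta$ and $1-\beta$, and multiplying them, gives the second bound.
\end{proof}

\begin{lemma}[Choice of the times]\label{lem:times}
There are $\tau_j>0$, $j\ge0$, with $\sum_j\tau_j=T/2$, such that $K_j:=K(\tau_j/2)$ satisfies $\log\log K_j=o(j)$.
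\end{lemma}

\begin{proof}
If $K(\tau)\le\exp(C\tau^{-A})$, it is enough to take $\tau_j$ proportional to $(j+1)^{-2}$.

In general, put $\ell(\tau):=\log\log K(\tau/2)>0$ and $F(\tau):=\int_0^\tau\ell$. The function $\ell/\sqrt F$ is decreasing and integrable on $(0,T)$, and tends to infinity at $0$. Let $a_j>0$ be the measure of the subset of $(0,T)$ where it exceeds $j$. Then $\sum a_j<\infty$. For large $j$ we have $\ell(2a_j)\le j\sqrt{F(2a_j)}=o(j)$. Take $\tau_j:=2a_j$ for $j\ge j_0$, with $j_0$ so large that these numbers add up to less than $T/2$. Share the remaining time equally among the indices $j<j_0$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:2}}

Take $\tau_j$ and $K_j$ from Lemma \ref{lem:times}. Put $t_j:=\sum_{i<j}\tau_i$, $I_j:=[t_j,t_{j+1}]$ and $\Theta_j:=C_*K_j^{s_1+2}$. Since $\log K_j\le e^{o(j)}$, we have
\begin{equation}\label{S}
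\log K_j=o(\kappa^j),\qquad S:=\sum_{j\ge0}\kappa^{-j-1}\log\Theta_j<\infty .
\end{equation}

\emph{The iteration.} Let $v_0:=u_{in}$, and assume that $[v_0]\le e^{-1-3S}$. By \eqref{interp} this holds if $\delta_*\le e^{-1-3S}$. Given $v_j$, we apply Lemma \ref{lem:step} on $I_j$, with initial datum $v_j$, and we let $v_{j+1}:=u(t_{j+1})$. We claim that this is possible for every $j$, and that
\begin{equation}\label{small}
\Theta_j[v_j]\le e^{-\kappa^j}.
\end{equation}
Suppose that the steps $i<j$ have been carried out. By \eqref{step2},
\[
\kappa^{-i-1}\log[v_{i+1}]\le\kappa^{-i}\log[v_i]+\kappa^{-i-1}\log\Theta_i\qquad(i<j).
\]
Summing, we get $\kappa^{-j}\log[v_j]\le\log[v_0]+S$. Also $\kappa^{-j}\log\Theta_j\le\kappa S\le2S$. These two bounds give \eqref{small}, so step $j$ can be carried out too. (If some $v_j$ vanishes, everything is zero from then on.)

We have defined $u$ and $f$ on $[0,T/2)$. The control vanishes near each $t_j$, and $u$ solves \eqref{NLS}.

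\emph{Decay in all intermediate norms.} By \eqref{step2} and \eqref{small},
\begin{equation}\label{low}
\|v_j\|_0\le e^{-\kappa^{j-1}}\|v_0\|_0\qquad(j\ge1).
\end{equation}
Let $v_0\in H^s$, with $s\ge s_1$. By Lemma \ref{lem:step}, $u$ and $f$ are continuous from $[0,T/2)$ to $H^s$. By \eqref{step1} and \eqref{S}, for every $\eta>0$,
\begin{equation}\label{hi}
\|v_j\|_s\le\Big(\prod_{i<j}C_sK_i^{s+1}\Big)\|v_0\|_s\le C_{s,\eta}\,e^{\eta\kappa^j}\|v_0\|_s .
\end{equation}
Let $0\le r<s$ and $q\ge0$. We interpolate between \eqref{low} and \eqref{hi}, with $\eta$ small, and use \eqref{S} once more. There is $c=c(r,s)>0$ such that
\begin{equation}\label{decay}
K_j^q\,\|v_j\|_r\le C_{q,r,s}\,e^{-c\kappa^j}\|v_0\|_s\qquad\forall j\ge0 .
\end{equation}
Together with \eqref{step1}, this gives, for $1<r<s$,
\[
\sup_{t\in I_j}\big(\|u(t)\|_r+\|f(t)\|_r\big)\le C_{r,s}\,e^{-c\kappa^j}\|u_{in}\|_s .
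\]
Hence $u$ and $f$ tend to zero in $H^r$ as $t\to T/2$, and \eqref{est} holds on $[0,T/2]$. If $u_{in}$ is smooth, \eqref{cost} and \eqref{decay} show that $f$ is smooth on $[0,T/2)\times M$, and that all its derivatives tend to zero as $t\to T/2$.

\emph{Reaching the target.} The density $\tilde G(x,y):=G(x,\bar y)$ also satisfies \eqref{G}. So the construction above provides a pair $(\tilde u,\tilde f)$ for $\tilde G$ that joins $\overline{u_{end}}$ to $0$ in time $T/2$. For $t\in[T/2,T]$ we set
\[
u(t):=\overline{\tilde u(T-t)},\qquad f(t):=-\overline{\tilde f(T-t)} .
\]
This pair solves \eqref{NLS}, vanishes at $t=T/2$, and satisfies $u(T)=u_{end}$. The resulting functions $u,f$ belong to $C([0,T],H^{s_0})$, solve \eqref{NLS} on $[0,T]$, and satisfy $(i)$. The construction does not depend on $s$.

For smooth data we have $f\in C^\infty([0,T]\times M)$ and $u\in C([0,T],H^r)$ for every $r$. Differentiating the equation in time then gives $(ii)$.

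Finally, by \eqref{est} with $r=s_0$ and $s=s_1$, we can reduce $\delta_*$ so that $\|u_{in}\|_{s_0}+\|f\|_{T,s_0}\le\delta_0$. Uniqueness then follows from Proposition \ref{prop:WP}. \qed

\subsection{Proof of Theorem \ref{thm:1}}

Choose a nonempty open set $\om_0$ with $\overline{\om_0}\subset\om$. Lemma \ref{lem:tori} on tori, and Lemma \ref{lem:res} on surfaces of negative curvature, give $\log\log K(\tau)\lesssim\log(1/\tau)$ for small $\tau$. Hence \eqref{LL} holds, and Theorem \ref{thm:2} applies. \qed

\subsection{Proof of Theorem \ref{thm:3}}

Take the standing waves of Lemma \ref{lem:wave} and the solutions $g_k$ of Lemma \ref{lem:modes}. Put
\[
\eta_k:=e^{-k}+\sup_t\|g_k(t)\|_{L^2(\om)},\qquad h_{in}:=\ii\sum_{k\text{ large}}\eta_k^{1/2}g_k(0).
\]
Since $\eta_k=O(k^{-\infty})$, the function $h_{in}$ is smooth. Suppose that $h\in C([0,T],L^2)$ solves \eqref{lin} in the sense of distributions, with $f\in L^2((0,T)\times\om)$, $h(0)=h_{in}$ and $h(T)=0$. As $\mathcal A$ is symmetric,
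\[
\frac d{dt}(h,\ii g_k)=(e^{-\ii\mu t}f,\ii g_k).
\]
The functions $g_k(0)$ are mutually orthogonal. Integrating in time, we obtain
\[
\pi\eta_k^{1/2}=(h_{in},\ii g_k(0))\le\sqrt T\,\|f\|_{L^2}\,\eta_k .
\]
This is false for large $k$. \qed

\section{Appendix A. Tame estimates}\label{sec:tame}

We recall the standard product and composition estimates (see \cite[Chapter 13]{Taylor}). If $p>d/2$, then
\begin{align}
\|bh\|_r&\lesssim\|b\|_p\|h\|_r&&(0\le r\le p),\label{p1}\\
\|bh\|_r&\lesssim\|b\|_p\|h\|_r+\|b\|_r\|h\|_p&&(r\ge p).\label{p2}
\end{align}
If $\Phi(x,y)$ is smooth, $\Phi(x,0)=0$, and $h$ stays in a bounded set of $L^\infty$, then $\|\Phi(\cdot,h)\|_r\lesssim\|h\|_r$ for all $r\ge0$.

From now on $p:=s_0-3>d/2$. Given smooth functions $u,f$ on $M$, put $X_r:=(\|u\|_r^2+\|f\|_r^2)^{1/2}$, and assume that $X_{s_0}\le1$. The function $r\mapsto X_r$ is nondecreasing and log-convex. Therefore
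\begin{equation}\label{XX}
X_aX_{a'}\le X_{\max(a,\,a',\,a+a'-s_0)} .
\end{equation}
Let $h$ be a function built from $u$ and $f$, and let $a\ge0$. We write $h\in\mO^a$ if
\[
\|h\|_r\le C_rX_{r+a}\qquad\forall r\ge0,
\]
with constants independent of $u$, of $f$, and of any spectral projector used to build $h$. Vectors and matrices are treated componentwise.

\begin{lemma}\label{lem:calc}
$(i)$ Spectral projectors of $\Lm$ preserve $\mO^a$. Differential operators of order $k$ with smooth coefficients map $\mO^a$ to $\mO^{a+k}$.

$(ii)$ If $b\in\mO^a$, $h\in\mO^{a'}$ and $a\le3$, then $bh\in\mO^{\max(a,a')}$.

$(iii)$ If $\Phi$ is smooth and $\Phi(x,0)=0$, then $\Phi(x,Du)\in\mO^1$. For any smooth $\Phi$, multiplication by $\Phi(x,Du)$ preserves $\mO^a$ for $a\ge1$.
\end{lemma}

\begin{proof}
Item $(i)$ is clear. In $(ii)$ we have $\|b\|_p\lesssim X_{s_0}\le1$, so \eqref{p1} settles the case $r\le p$. For $r\ge p$ we use \eqref{p2} and \eqref{XX}:
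\[
\|b\|_r\|h\|_p\lesssim X_{r+a}X_{p+a'}\le X_{\max(r+a,\,p+a',\,r+a+a'-3)}\le X_{r+\max(a,a')} .
\]
Item $(iii)$ follows from the composition estimate and from $(ii)$.
\end{proof}

\section{Appendix B. Well-posedness of the forced equation}\label{sec:WP}

Let $\Pi_\nu$, $\nu\ge0$, be the spectral projector on $\{\Lm\le2^\nu\}$. For $\Pi=\Pi_\nu$ we consider the finite-dimensional system
\begin{equation}\label{gal}
\pa_tu=\ii\big(-\Delta u+\Pi\mN(u)\big)+f,\qquad u(0)=v,
\end{equation}
where $v$ and $f(t)$ lie in the range of $\Pi$, and $f$ is continuous in time. We call a solution \emph{$\rho$-small} if $\|u(t)\|_{s_0}+\|f(t)\|_{s_0}\le\rho$ at all times.

\begin{lemma}\label{lem:energy}
There is $\rho\in(0,1]$ such that all $\rho$-small solutions of \eqref{gal} on $[0,\tau]$, $\tau\le T$, satisfy
\begin{align}
\|u-\tilde u\|_{\tau,1}&\le C\Big(\|v-\tilde v\|_1+\int_0^\tau\|f-\tilde f\|_1\,dt\Big),\label{E1}\\
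\|u\|_{\tau,m}&\le C_m\Big(\|v\|_m+\int_0^\tau\|f\|_m\,dt\Big)\qquad\text{for all odd }m\ge5.\label{Em}
\end{align}
The number $\rho$ does not depend on $m$, and no constant depends on $\Pi$.
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:calc} at each fixed time. Put
\[
b:=(\nabla_y^2G)(x,Du),\qquad B:=\mN'(u)=D^*bD,\qquad A:=\Lm^2+B,\qquad L:=\ii\Pi A .
\]
The operator $A$ is symmetric. We have $b\in\mO^1$ and $\mN(u)\in\mO^2$. Hence $\pa_tu\in\mO^2$ and $\pa_tb\in\mO^3$. In particular $\|\pa_tb\|_{L^\infty}\lesssim X_{s_0}\le1$, and
\begin{equation}\label{maps}
L\,\mO^a\subset\mO^{a+2}\quad(a\ge0),\qquad(\pa_tB)\,\mO^a\subset\mO^{a+2}\quad(a\ge2).
\end{equation}
Since $\|b\|_{p+2}\lesssim\rho$, estimate \eqref{p1}, with $p+2$ in place of $p$, gives $\|Bz\|_1\lesssim\rho\|z\|_3$. Also $|(Bz,z)|\lesssim\rho\|z\|_1^2$. We fix $\rho$ so small that, for $z=\Pi z$,
\begin{equation}\label{coer}
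\tfrac12\|z\|_1^2\le(Az,z)\le2\|z\|_1^2,\qquad\|Lz\|_1\ge\tfrac12\|z\|_3 .
\end{equation}

\emph{Step 1: the linear energy.} Let $z=\Pi z$ solve $\pa_tz=Lz+g$. The Hamiltonian structure gives $(Az,Lz)=(\Pi Az,\ii\Pi Az)=0$. Therefore
\begin{equation}\label{lin-en}
\frac d{dt}(Az,z)=\big((\pa_tb)Dz,Dz\big)+2(Az,g)\lesssim\|z\|_1^2+\|z\|_1\|g\|_1 .
\end{equation}
The difference $z=u-\tilde u$ solves such an equation, with $g=f-\tilde f-\ii z$ and with $b$ replaced by $\int_0^1(\nabla_y^2G)(x,D\tilde u+\lambda Dz)\,d\lambda$. This matrix and its time derivative obey the same $L^\infty$ bounds as $b$ and $\pa_tb$. So Gronwall's lemma yields \eqref{E1}.

\emph{Step 2: higher energies.} Define
\[
w_0:=u,\qquad w_1:=\ii\big(\Lm^2u+\Pi\mN(u)\big),\qquad w_{j+1}:=Lw_j\quad(j\ge1).
\]
Then $w_j\in\mO^{2j}$. Since $\pa_tu=w_1+f-\ii u$ and $\pa_tw_1=L\pa_tu$, we have $\pa_tw_j=Lw_j+g_j$ for $j\ge1$, where
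\[
g_1:=L(f-\ii u),\qquad g_{j+1}:=Lg_j+\ii\Pi(\pa_tB)w_j .
\]
By \eqref{maps}, $g_j\in\mO^{2j}$. Let $m=2k+1$ with $k\ge2$, and put $\mathcal E:=(Aw_k,w_k)+\|u\|_0^2$. Using \eqref{lin-en}, and $\|\pa_tu\|_0\lesssim X_2$, we get
\[
\frac{d\mathcal E}{dt}\lesssim\big(\|w_k\|_1+\|u\|_0\big)\big(\|u\|_m+\|f\|_m\big).
\]
Thus \eqref{Em} follows from Gronwall's lemma, once we know that $\mathcal E$ is comparable to $\|u\|_m^2$.

\emph{Step 3: equivalence of the norms.} The functions $w_j$ do not involve $f$. In this step we therefore use the classes $\mO^a$ defined with $f=0$, that is, with $X_r=\|u\|_r$. The bound $\mathcal E\lesssim\|u\|_m^2$ is then immediate. For the converse we claim that
\begin{equation}\label{comm}
[\Lm^2,L]\,\mO^a\subset\mO^{a+3}\quad(a\ge1),\qquad\Lm^2w_1-L\Lm^2u\in\mO^3 .
\end{equation}
For the first claim, note that $[\Lm^2,L]=\ii\Pi[\Lm^2,B]$ and
\[
[\Lm^2,B]=[\Lm^2,D^*]\,bD+D^*[\Lm^2,b]\,D+D^*b\,[\Lm^2,D].
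\]
The commutators with $D$ and $D^*$ are differential operators of order two. Moreover $[\Lm^2,b]h=-(\Delta b)h-2\nabla b\cdot\nabla h$, with $\Delta b\in\mO^3$ and $\nabla b\in\mO^2$. So Lemma \ref{lem:calc} gives the claim.

For the second claim, let $\Psi:=(\nabla_yG)(x,Du)\in\mO^1$. By the chain rule and Lemma \ref{lem:calc}, $\Lm^2\Psi-bD\Lm^2u\in\mO^2$. Indeed, the terms with three derivatives on $u$ cancel, and each remaining term is either in $\mO^1$ or a smooth function of $(x,Du)$ times one or two factors in $\mO^2$. Applying $D^*$, and using $[\Lm^2,D^*]\Psi\in\mO^3$, we obtain $\Lm^2\mN(u)-B\Lm^2u\in\mO^3$. This proves \eqref{comm}.

Let $0\le j<k$ and $l:=k-j-1$. If $j=0$, then $l\ge1$. Repeated use of \eqref{comm} shows that
\[
\Lm^{2l}w_{j+1}-L\Lm^{2l}w_j\in\mO^{2k-1}.
\]
Taking the $H^1$ norm and using \eqref{coer}, we get
\[
\|w_j\|_{2l+3}\le2\|w_{j+1}\|_{2l+1}+C_m\|u\|_{m-1}.
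\]
Chaining these $k$ inequalities gives $\|u\|_m\le2^k\|w_k\|_1+C_m\|u\|_{m-1}$. Finally we interpolate $\|u\|_{m-1}$ between $\|u\|_m$ and $\|u\|_0$, and conclude that $\|u\|_m^2\le C_m\mathcal E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:WP}]
Put $\pi_0:=\Pi_0$, $\pi_l:=\Pi_l-\Pi_{l-1}$ for $l\ge1$, and
\[
d_l:=\|\pi_lv\|_0+\int_0^\tau\|\pi_lf\|_0\,dt,\qquad
e_l:=\sum_{l'\ge0}\min\big(2^{l'-l},2^{m(l'-l)}\big)\,d_{l'},
\]
where $m\ge5$ is odd. By the inequalities of Young and Minkowski, for $1<s<m$,
\begin{equation}\label{env}
\Big(\sum_l2^{2ls}e_l^2\Big)^{1/2}\lesssim\Big(\sum_l2^{2ls}d_l^2\Big)^{1/2}\lesssim\|v\|_s+\|f\|_{\tau,s} .
\end{equation}

Fix $\nu$. For $0\le j\le\nu$, let $u^{\nu,j}$ solve \eqref{gal} with $\Pi=\Pi_\nu$ and data $(\Pi_jv,\Pi_jf)$. Let $[0,\tau']$ be an interval on which these finitely many solutions exist and are $\rho$-small. We claim that
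\begin{equation}\label{block}
\|\pi_lu^{\nu,j}\|_{\tau',0}\le C_m\,e_l\qquad\forall l\ge0 .
\end{equation}
If $l\ge j$, this follows from \eqref{Em}. If $l<j$, we write $u^{\nu,j}=(u^{\nu,j}-u^{\nu,l})+u^{\nu,l}$, and apply \eqref{E1} to the first term and \eqref{Em} to the second.

Take $m>s_0$. Then \eqref{env} and \eqref{block} give $\|u^{\nu,j}\|_{\tau',s_0}\le C\delta_0$. For small $\delta_0$, all the solutions are therefore $\rho/2$-small on $[0,\tau']$. By continuity, they exist and are $\rho/2$-small on the whole of $[0,\tau]$.

By \eqref{env} and \eqref{block}, the high-frequency tails of $u^{\nu,\nu}$ are small in $C([0,\tau],H^{s_0})$, uniformly in $\nu$. By the equation, $\pa_tu^{\nu,\nu}$ is bounded in $L^2$. Ascoli's theorem gives a subsequence that converges in $C([0,\tau],H^{s_0})$ to a $\rho/2$-small solution $u$ of \eqref{NLS}. The limit inherits \eqref{block} for every odd $m\ge5$. Given $s>1$, choose $m>s$. Then \eqref{env} shows that $\sum_l\pi_lu$ converges in $C([0,\tau],H^s)$, and that \eqref{tame} holds.

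It remains to prove uniqueness. A solution in $C([0,\tau],H^{s_0})$ lies in $C^1([0,\tau],H^{s_0-2})$, and $s_0>3$. So the proof of \eqref{E1} applies to $\rho$-small solutions of \eqref{NLS}, with $\Pi$ replaced by the identity. Any other solution is $\rho$-small near each time at which it agrees with $u$. By \eqref{E1} and continuity, it agrees with $u$ on all of $[0,\tau]$.
\end{proof}

\begin{footnotesize}
\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{ACU} F. Alabau-Boussouira, P. Cannarsa, C. Urbani, \emph{Exact controllability to eigensolutions for evolution equations of parabolic type via bilinear control}, NoDEA 29 (2022).

\bibitem{ABH} T. Alazard, P. Baldi, D. Han-Kwan, \emph{Control of water waves}, J. Eur. Math. Soc. 20 (2018), 657--745.

\bibitem{AM} N. Anantharaman, F. Maci\`a, \emph{Semiclassical measures for the Schr\"odinger equation on the torus}, J. Eur. Math. Soc. 16 (2014), 1253--1288.

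\bibitem{BFH} P. Baldi, G. Floridia, E. Haus, \emph{Exact controllability for quasi-linear perturbations of KdV}, Anal. PDE 10 (2017), 281--322.

\bibitem{BH} P. Baldi, E. Haus, \emph{A Nash-Moser-H\"ormander implicit function theorem with applications to control and Cauchy problems for PDEs}, J. Funct. Anal. 273 (2017), 3875--3900.

\bibitem{BHM} P. Baldi, E. Haus, R. Montalto, \emph{Controllability of quasi-linear Hamiltonian NLS equations}, J. Differential Equations 264 (2018), 1786--1840; arXiv:1610.09196.

\bibitem{BS} J. L. Bona, R. Smith, \emph{The initial-value problem for the Korteweg-de Vries equation}, Philos. Trans. Roy. Soc. London A 278 (1975), 555--601.

\bibitem{BZhu} N. Burq, H. Zhu, \emph{Observability of Schr\"odinger propagators on tori in rough settings}, arXiv:2509.23965.

\bibitem{BZ} N. Burq, M. Zworski, \emph{Geometric control in the presence of a black box}, J. Amer. Math. Soc. 17 (2004), 443--471.

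\bibitem{DGL} B. Dehman, P. G\'erard, G. Lebeau, \emph{Stabilization and control for the nonlinear Schr\"odinger equation on a compact surface}, Math. Z. 254 (2006), 729--749.

\bibitem{DL} B. Dehman, G. Lebeau, \emph{Analysis of the HUM control operator and exact controllability for semilinear waves in uniform time}, SIAM J. Control Optim. 48 (2009), 521--550.

\bibitem{DJN} S. Dyatlov, L. Jin, S. Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. 35 (2022), 361--465.

\bibitem{DZ} S. Dyatlov, M. Zworski, \emph{Mathematical theory of scattering resonances}, Amer. Math. Soc., 2019.

\bibitem{FI} R. Feola, F. Iandoli, \emph{Local well-posedness for the quasi-linear Hamiltonian Schr\"odinger equation on tori}, J. Math. Pures Appl. 157 (2022), 243--281.

\bibitem{Haraux} A. Haraux, \emph{S\'eries lacunaires et contr\^ole semi-interne des vibrations d'une plaque rectangulaire}, J. Math. Pures Appl. 68 (1989), 457--465.

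\bibitem{Ian} F. Iandoli, \emph{On the quasilinear Schr\"odinger equations on tori}, arXiv:2309.06117.

\bibitem{IN} F. Iandoli, J. Niu, \emph{Controllability of quasi-linear Hamiltonian Schr\"odinger equations on tori}, arXiv:2303.09625.

\bibitem{Jaffard} S. Jaffard, \emph{Contr\^ole interne exact des vibrations d'une plaque rectangulaire}, Port. Math. 47 (1990), 423--429.

\bibitem{JL} D. Jerison, G. Lebeau, \emph{Nodal sets of sums of eigenfunctions}, in: Harmonic analysis and partial differential equations, Univ. Chicago Press, 1999, 223--239.

\bibitem{Jin} L. Jin, \emph{Control for Schr\"odinger equation on hyperbolic surfaces}, Math. Res. Lett. 25 (2018), 1865--1877.

\bibitem{Komornik} V. Komornik, \emph{On the exact internal controllability of a Petrowsky system}, J. Math. Pures Appl. 71 (1992), 331--342.

\bibitem{Laurent} C. Laurent, \emph{Global controllability and stabilization for the nonlinear Schr\"odinger equation on an interval}, ESAIM Control Optim. Calc. Var. 16 (2010), 356--379.

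\bibitem{LY} K. Le Balc'h, J. Yu, \emph{Quantitative observability of the Schr\"odinger equation in the torus from open sets}, arXiv:2605.02480.

\bibitem{Lebeau} G. Lebeau, \emph{Contr\^ole de l'\'equation de Schr\"odinger}, J. Math. Pures Appl. 71 (1992), 267--291.

\bibitem{LR} G. Lebeau, L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995), 335--356.

\bibitem{LTT} Y. Liu, T. Takahashi, M. Tucsnak, \emph{Single input controllability of a simplified fluid-structure interaction model}, ESAIM Control Optim. Calc. Var. 19 (2013), 20--42.

\bibitem{Miller} L. Miller, \emph{How violent are fast controls for Schr\"odinger and plate vibrations?}, Arch. Ration. Mech. Anal. 172 (2004), 429--456.

\bibitem{RZ} L. Rosier, B.-Y. Zhang, \emph{Control and stabilization of the nonlinear Schr\"odinger equation on rectangles}, Math. Models Methods Appl. Sci. 20 (2010), 2293--2347.

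\bibitem{Taylor} M. E. Taylor, \emph{Partial differential equations III. Nonlinear equations}, 2nd ed., Springer, 2011.

\bibitem{TT} G. Tenenbaum, M. Tucsnak, \emph{Fast and strongly localized observation for the Schr\"odinger equation}, Trans. Amer. Math. Soc. 361 (2009), 951--977.

\bibitem{Zhu} H. Zhu, \emph{Control of three dimensional water waves}, Arch. Ration. Mech. Anal. 236 (2020), 893--966.

\end{thebibliography}
\end{footnotesize}

\end{document}
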